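\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the differentiability of the $p$-walk dimension\\ on generalized Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every generalized Sierpi\'nski carpet, the $p$-walk dimension $\beta_p$ is shown to be a continuously differentiable function of $p\in(1,+\infty)$. Every non-zero $p$-energy measure is exact dimensional, with dimension $d_h-\beta_p+p\beta_p'<d_h$, and every function of finite $p$-energy has pointwise H\"older exponent $\beta_p'$ almost everywhere with respect to its energy measure.
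\end{abstract}

\section{Introduction}

Brownian motion on the Sierpi\'nski carpet and on its higher dimensional analogs was constructed by Barlow and Bass \cite{BB89,BB99}; see also Kusuoka and Zhou \cite{KZ92}. Its uniqueness is due to Barlow, Bass, Kumagai and Teplyaev \cite{BBKT10}. Two features separate it from Euclidean Brownian motion. Its walk dimension $\beta_2$ is larger than $2$, and its energy measures are singular with respect to Hausdorff measure. Singularity was discovered by Kusuoka \cite{Kus89} on gaskets, proved by Hino \cite{Hin05} on carpets, and deduced from anomalous scaling by Kajino and Murugan \cite{KM20}. On gaskets the energy measures are described by products of finitely many matrices. No such description is available on carpets.

The Dirichlet form is one member of a family of $p$-energies, $p\in(1,+\infty)$. These were constructed for large $p$ by Shimizu \cite{Shi24} and Kigami \cite{Kig23}, for all $p$ on the standard planar carpet by Murugan and Shimizu \cite{MS25}, and for all $p$ on all generalized carpets by Murugan \cite{Mur26}. Yang \cite{Yan26a} proved that the $p$-energy on the standard planar carpet is unique. One of the two main steps in that proof is a zero-one law for the energy measures.

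Each carpet therefore carries a function $p\mapsto\beta_p$, the $p$-walk dimension, and a family of energy measures. H\"older's inequality shows that $\beta_p$ is continuous and that $\beta_p/p$ is non-increasing. It is known that $\beta_p>p$ \cite{Shi24,KS}, and the strict monotonicity of $\beta_p/p$ is studied in \cite{Yan26b}. Since $\beta_p$ is the exponential growth rate of a minimal energy, it plays the role of a pressure. In statistical mechanics, uniqueness of the equilibrium state goes together with differentiability of the pressure, and the derivative determines the entropy. This suggests the following.

\vspace{5pt}
\noindent\textbf{Question}: Is $\beta_p$ differentiable at every $p$, and does it determine the dimension of the energy measures?
\vspace{5pt}

We show that both answers are positive on every generalized Sierpi\'nski carpet, including the Menger sponge; see Theorems \ref{thm_C1} and \ref{thm_dim}. If $\delta_p$ denotes the common dimension of the $p$-energy measures and $d_h$ the Hausdorff dimension of the carpet, then
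$$\frac{\beta_p}{p}=1+\int_p^{+\infty}\frac{d_h-\delta_q}{q^2}\,\mathrm{d}q .$$
Thus anomalous scaling and singularity of energy measures are related by an identity. To our knowledge, the existence of $\delta_p$ and the inequality $\delta_p<d_h$ are new even for Brownian motion on the standard carpet. For a finite network, the derivative of the resistance in $p$ is an entropy of the current distribution, a relation used in the physics literature \cite{BMAH87}. The problem is to exchange this derivative with the scaling limit.

The usual tools do not give this exchange. The function $\beta_p$ has no evident convexity, the optimal potentials do not restrict to optimal potentials on smaller cells, and there is no linear transfer operator. The zero-one law of \cite{Yan26a} concerns a single exponent and gives no rate, while we need an exponential estimate and a comparison between different exponents. We neither use nor prove uniqueness of the $p$-energy on general carpets, and we do not know whether $\beta_p$ has a second derivative everywhere.

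In outline, we argue as follows. We prove a Poincar\'e inequality in which the gradient is integrated along the reflected copies of an arbitrary random path. We apply it to a piece of one optimal potential and a piece of another optimal current. This shows that any two pieces of the energy overlap at every depth, and hence that they all have the same entropy. An exponential moment estimate follows, and gives matching upper and lower bounds for $\beta_q-\beta_p$.

\section{Statement of main results}

We write $X\lesssim Y$ if $X\le CY$ for a positive constant $C$, and $X\asymp Y$ if also $Y\lesssim X$. The dependence of constants is specified in each section. We write $p'=p/(p-1)$, and $\|\cdot\|_p$ is the norm for the counting measure. Points $x,y\in\bZ^d$ are adjacent if $|x-y|_1=1$. A path is a finite sequence of points in which consecutive terms are equal or adjacent.

Fix integers $d\ge2$, $L\ge3$ and a set $S\subsetneq\{0,\ldots,L-1\}^d$, and let $N=\#S$. Let $\cO$ be the isometry group of the cube, which acts on each set $\{0,\ldots,L^n-1\}^d$. As in \cite{BB99,BBKT10,Mur26}, we assume the following.
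\begin{enumerate}[label=(GSC\arabic*),leftmargin=5em]
\item $S$ is invariant under $\cO$.
\item $S$ is connected.
\item Any $x,y\in S$ with $|x-y|_\infty=1$ are joined in $S$ by a path of length $|x-y|_1$.
\item $\{0,\ldots,L-1\}\times\{0\}^{d-1}\subseteq S$.
\end{enumerate}
Let $V_0=\{0\}$ and $V_{n+1}=LV_n+S$. By induction, $V_n$ has the same four properties with $L^n$ in place of $L$. For $x\in V_n$ let $F_{n,x}(y)=L^{-n}(x+y)$. The generalized Sierpi\'nski carpet is the non-empty compact set $K=\bigcup_{x\in S}F_{1,x}(K)$. Its Hausdorff dimension is $d_h=\log N/\log L$. Let $m_K$ be its normalized Hausdorff measure, and let $M_nf(x)$ be the $m_K$-average of $f$ over $F_{n,x}(K)$.

For a function $f$ on a finite set $A\subseteq\bZ^d$ and an edge $e=\{x,y\}\subseteq A$, let $|\nabla_ef|=|f(x)-f(y)|$. Let $f_A$ be the average of $f$ over $A$, and let
$$\cE_A(f)=\sum_{e\subseteq A}|\nabla_ef|^p,\qquad|\nabla f|(x)=\max_{x\in e\subseteq A}|\nabla_ef|.$$
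For $n\ge1$ let $u_n=u_{n,p}$ minimize $\cE_{V_n}$ among functions equal to $0$ on $\{x_1=0\}$ and to $1$ on $\{x_1=L^n-1\}$. Let $R_n=1/\cE_{V_n}(u_n)$ and $R_0=1$. The limit $\rho=\rho(p)=\lim_nR_n^{1/n}$ exists; see \cite{BB90,BK13,Kwa20,AE} or Proposition \ref{prop_PI} below. The $p$-walk dimension is
$$\beta_p=\frac{\log(N\rho(p))}{\log L}.$$

Our first main result is as follows.

\begin{theorem}\label{thm_C1}
The function $p\mapsto\beta_p$ is continuously differentiable on $(1,+\infty)$. For any $p$ and $\eps>0$ there are $c,C>0$ such that, for all $n\ge1$,
\begin{equation}\label{eq_LD}
R_n\sum_{e:\ |\log_L|\nabla_eu_n|+n\beta_p'|>\eps n}|\nabla_eu_n|^p\le Ce^{-cn}.
\end{equation}
\end{theorem}

Let $\cF$ be the space of $f\in L^p(K;m_K)$ with $\sup_n\rho^n\cE_{V_n}(M_nf)<+\infty$. For such $f$ and a ball $B=B(x,r)$ in $K$, let $\omega_f(x,r)$ be the $L^p$ mean oscillation of $f$ on $B$, that is,
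$$\omega_f(x,r)^p=\frac1{m_K(B)}\int_B|f-f_B|^p\,\mathrm{d}m_K,$$
where $f_B$ is the $m_K$-average.

\begin{definition}\label{def_energy}
A self-similar $p$-energy consists of a functional $\cE:\cF\to[0,+\infty)$ and Borel measures $\Gamma(f)$ on $K$ of total mass $\cE(f)$, such that for all $f\in\cF$:
\begin{enumerate}[label=\textup{(E\arabic*)},leftmargin=4em]
\item $\cE(f)\asymp\sup_n\rho^n\cE_{V_n}(M_nf)$;
\item $\Gamma(f)=\rho^n\sum_{x\in V_n}(F_{n,x})_*\Gamma(f\circ F_{n,x})$ for all $n$;
\item $\omega_f(x,r)^p\lesssim r^{\beta_p-d_h}\Gamma(f)(B(x,Ar))$ for $x\in K$ and $0<r\le\operatorname{diam}K$, with a fixed $A\ge1$.
\end{enumerate}
\end{definition}

Such energies exist by \cite[Theorems 1.1, 1.2 and 1.5]{MS25} on the standard planar carpet, and by \cite[Theorems 4.2, 4.8 and 4.9]{Mur26} in general. They have further properties which we do not need. Define
$$\delta_p:=d_h-\beta_p+p\beta_p'.$$

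\begin{theorem}\label{thm_dim}
Let $p\in(1,+\infty)$ and fix any self-similar $p$-energy. For any $f\in\cF$ and $\Gamma(f)$-a.e.\ $x\in K$,
$$\lim_{r\downarrow0}\frac{\log\Gamma(f)(B(x,r))}{\log r}=\delta_p,\qquad\liminf_{r\downarrow0}\frac{\log\omega_f(x,r)}{\log r}=\beta_p'.$$
\end{theorem}

\begin{corollary}\label{cor_drop}
For any $p\in(1,+\infty)$ we have $\delta_p<d_h$, and
$$\frac{\mathrm{d}}{\mathrm{d}p}\frac{\beta_p}{p}=-\frac{d_h-\delta_p}{p^2}<0,\qquad\frac{\beta_p}{p}=1+\int_p^{+\infty}\frac{d_h-\delta_q}{q^2}\,\mathrm{d}q.$$
\end{corollary}

The proofs are self-contained, except that the strict inequality in Corollary \ref{cor_drop} uses the fact that $\beta_p>p$ on every generalized Sierpi\'nski carpet \cite[Theorem 9.8]{KS}.

Several of the ideas come from earlier work. Reflecting paths is a device of Barlow and Bass \cite{BB90} and of Bourdon and Kleiner \cite{BK13}. The unweighted Poincar\'e inequality in Proposition \ref{prop_PI}(a) is Murugan's theorem \cite{Mur26}, and we follow his scheme of telescoping over scales and absorbing the best constant. We stop paths at a random height, in place of his boundary decay estimate. This makes the argument work for arbitrary paths, with constants independent of $p$, and we need both features. Averaging entropies over scales is in the spirit of Hochman and Shmerkin \cite{HS12}. The choice of a good scale in Section \ref{sec_entropy} is the standard energy increment argument for ergodic averages; see \cite{AGT10}.

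Section \ref{sec_PI} contains the Poincar\'e inequality along random paths. In Section \ref{sec_potential} we prove the overlap of two pieces of energy, and in Section \ref{sec_entropy} the uniqueness of the entropy. Theorem \ref{thm_C1} and Corollary \ref{cor_drop} are proved in Section \ref{sec_C1}, and Theorem \ref{thm_dim} in Section \ref{sec_dim}.

\section{A Poincar\'e inequality along random paths}\label{sec_PI}

In this section, constants depend only on $(d,L,S)$, and not on $p$. Write $r_n=R_n^{1/p}$.

A \emph{block of size $m$} is a set $Q=L^mz+V_m$ with $z\in\bZ^d$. Its cube is $\square_Q=L^mz+\{0,\ldots,L^m-1\}^d$. Two blocks of size $m$ are adjacent if their indices $z$ are adjacent, and they are then joined by an edge. Inside a given union of blocks of size $m$, we denote by $Q^{(k)}$ the union of those whose index $z'$ satisfies $|z'-z|_\infty\le k$. The blocks of size $m-i$ in $Q$, or in $Q^{(k)}$, are said to have \emph{depth $i$}. Those in $Q$ are indexed by $V_i$.

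Let $\varphi_m:\bZ^d\to\{0,\ldots,L^m-1\}^d$ be the folding map, obtained by successive reflections in the hyperplanes separating the cubes. It maps paths to paths, and each block of size $m$ bijectively onto $V_m$.

For a random path $\gamma$, write
$$\eta(x)=\bP(x\in\gamma),\qquad\eta[Q]=\bP(\gamma\cap Q\ne\emptyset).$$
We call $\eta$ the \emph{density} of $\gamma$. A \emph{crossing} of $V_m$ is a path in $V_m$ that meets two opposite faces of the cube.

\begin{lemma}\label{lem_dual}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Any random crossing of $V_m$ satisfies $\|\eta\|_{p'}\gtrsim r_m$.
\item For $m\ge1$ there is a random path from $\{x_1=0\}$ to $\{x_1=L^m-1\}$, along which $u_m$ increases strictly, and which uses each edge $e$ with probability $R_m|\nabla_eu_m|^{p-1}$. It satisfies $\|\eta\|_{p'}\lesssim r_m$.
\end{enumerate}
\end{lemma}

We call the path in (b), or the one-point path if $m=0$, the \emph{optimal crossing}.

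\begin{proof}
(a) The case $m=0$ is trivial. Let $g$ be the sum of the gradients $|\nabla u|$ of the $d$ potentials obtained from $u_m$ by exchanging the first coordinate with each coordinate. The sum of $g$ over the vertices of any crossing is at least $1$. Hence $1\le\|\eta\|_{p'}\|g\|_p\lesssim\|\eta\|_{p'}/r_m$.

(b) Orient edges in the direction in which $u_m$ increases, and let $J(e)=R_m|\nabla_eu_m|^{p-1}$. By the Euler--Lagrange equation, $J$ is conserved off the two faces. Since $0\le u_m\le1$, nothing enters the first face or leaves the second. The total flux is $\sum_eJ(e)|\nabla_eu_m|=1$. The flow has no cycles, so it is a convex combination of unit flows along simple paths. Finally, $\eta(x)\le\sum_{e\ni x}J(e)$ and $\|J\|_{p'}=r_m$.
\end{proof}

\begin{lemma}\label{lem_flux}
Let $\gamma$ be a random path in a union of blocks of size $m$, and let $Q$ be one of them. Assume that $\gamma$ always contains a point at $\ell^\infty$-distance at least $L^m$ from $\square_Q$. Whenever $\gamma$ meets $Q$, it has a subpath in $Q^{(1)}$ which $\varphi_m$ maps to a crossing of $V_m$. Moreover,
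$$\eta[Q]\lesssim r_m^{-1}\|\eta1_{Q^{(1)}}\|_{p'}.$$
\end{lemma}

\begin{proof}
Follow $\gamma$, forwards or backwards, from a point of $Q$ until the distance from $\square_Q$ first equals $L^m$. One coordinate then runs through the full width of a neighboring cube, so the folded subpath is a crossing. Conditionally on $\gamma\cap Q\ne\emptyset$, its density at $y$ is at most $\eta[Q]^{-1}\sum\eta(x)$, the sum being over the at most $3^d$ points $x\in Q^{(1)}$ with $\varphi_m(x)=y$. Now apply Lemma \ref{lem_dual}(a).
\end{proof}

For a random crossing of $V_m$ and $0\le i\le m$, we obtain
\begin{equation}\label{eq_coarse}
\Big(\sum_{P\text{ of depth }i}\eta[P]^{p'}\Big)^{1/p'}\lesssim r_{m-i}^{-1}\|\eta\|_{p'}.
\end{equation}
This follows from Lemma \ref{lem_flux} if $i\ge1$, and from Lemma \ref{lem_dual}(a) if $i=0$. The blocks of depth $i$ visited by a crossing form a crossing of $V_i$. Applying \eqref{eq_coarse} to the optimal crossing gives the first inequality below, and the test function $x_1/(L^k-1)$ gives the second:
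\begin{equation}\label{eq_super}
r_ir_{m-i}\lesssim r_m,\qquad N^{k/p}r_k\gtrsim L^k.
\end{equation}

Let $T_n<+\infty$ be the least constant such that
$$|f_A-f_B|\le T_nr_m\cE_{A\cup B}(f)^{1/p}$$
for all $m\le n$, all adjacent blocks $A,B$ of size $m$, and all $f$. Given a random crossing of $V_m$, let $\widetilde\eta$ be the $L^m\bZ^d$-periodic function equal to $\sum_{g\in\cO}\eta\circ g$ on $V_m$.

\begin{lemma}\label{lem_weighted}
Let $A,B$ be adjacent blocks of size $m+k$. For any random crossing of $V_m$ and any $f$ on $A\cup B$,
$$|f_A-f_B|\le\sum_{x\in A\cup B}\widetilde\eta(x)|\nabla f|(x)+CT_mN^{-k/p}\|\eta\|_{p'}\cE_{A\cup B}(f)^{1/p}.$$
\end{lemma}

\begin{proof}
First, the set $G=\bigcup_{g\in\cO}g\gamma$ is connected. To see this, suppose that $\gamma$ meets both faces perpendicular to the first axis. Then $\gamma$ has a vertex fixed, or an edge reversed, by the reflection $x_1\mapsto L^m-1-x_1$. For each $i\ge2$ it also has a vertex with $x_1=x_i$, because $x_1-x_i$ changes by at most $1$ at each step. So this reflection and the transpositions $(1\,i)$ preserve the component of $G$ containing $\gamma$. They generate $\cO$, which proves the claim.

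The set $G$ is $\cO$-invariant and meets every face, so its translates in adjacent blocks are joined by an edge. Hence the union $G^*$ of its translates in all blocks of size $m$ in $A\cup B$ is connected. Also $\bP(x\in G^*)\le\widetilde\eta(x)$.

Let $Z$ be uniform on $\{0,\ldots,L^m-1\}$ and independent of $\gamma$. Choose a direction in which $\gamma$ crosses, and let $\xi$ be the first vertex of $\gamma$ whose coordinate in this direction equals $Z$. For a block $P\subseteq V_m$ of depth $i$,
$$\bP(\xi\in P)\le L^{-i}\eta[P].$$
For a block $Q\subseteq A\cup B$ of size $m$, let $\xi_Q$ be the translate of $\xi$ in $Q$. Since $G^*$ is connected, for any two such blocks,
\begin{equation}\label{eq_marks}
\bE|f(\xi_Q)-f(\xi_{Q'})|\le\sum_{x\in A\cup B}\widetilde\eta(x)|\nabla f|(x).
\end{equation}

Let $P\subseteq Q$ have depth $i<m$, and let $P'\subseteq P$ have depth $i+1$. By (GSC2), the definition of $T_m$ and \eqref{eq_super},
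$$|f_{P'}-f_P|\lesssim T_mr_{m-i}\cE_P(f)^{1/p}.$$
We telescope along the blocks containing $\xi_Q$, and use H\"older's inequality and \eqref{eq_coarse}:
$$\bE|f(\xi_Q)-f_Q|\lesssim T_m\sum_{i<m}L^{-i}r_{m-i}\sum_{P\text{ of depth }i}\eta[P]\cE_P(f)^{1/p}\lesssim T_m\|\eta\|_{p'}\cE_Q(f)^{1/p}.$$
Combine this with \eqref{eq_marks}, and average over the $N^k$ blocks $Q\subseteq A$ and the $N^k$ blocks $Q'\subseteq B$. The result follows, since $N^{-k}\sum_{Q\subseteq A}\cE_Q(f)^{1/p}\le N^{-k/p}\cE_A(f)^{1/p}$.
\end{proof}

Let $\bV_n=V_n+\{-L^n,0,L^n\}e_1$ be a row of three copies of $V_n$. Let $\sigma_0$ and $\sigma_1$ be the reflections $x_1\mapsto-1-x_1$ and $x_1\mapsto2L^n-1-x_1$. We extend $u_n$ to $\bV_n$ by $-u_n\circ\sigma_0$ on the left copy and by $2-u_n\circ\sigma_1$ on the right copy. Its gradient vanishes on the edges between different copies.

\begin{proposition}\label{prop_PI}
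\begin{enumerate}[label=\textup{(\alph*)}]
\item The constants $T_n$ are bounded by a constant depending only on $(d,L,S)$. In particular, Lemma \ref{lem_weighted} holds without the factor $T_m$.
\item With $\lambda:=\rho^{1/p}$, we have $r_n\asymp\lambda^n$ and $L\le N^{1/p}\lambda\le N^{1/p}L^{1/p'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Apply Lemma \ref{lem_weighted} to the optimal crossing. By H\"older's inequality and \eqref{eq_super},
$$|f_A-f_B|\le\big(C_k+CL^{-k}T_m\big)r_{m+k}\cE_{A\cup B}(f)^{1/p},$$
where $C_k$ depends also on $k$. Fix $k$ with $CL^{-k}\le1/2$. Then $T_n\le\max\{T_k,C_k+T_n/2\}$ for all $n$. Moreover, $T_k$ is bounded independently of $p$, by connectedness and \eqref{eq_super}.

(b) Let $n=i+m$ with $i\ge1$, and let $v$ be the function on $\bV_i$ given by the averages of $u_n$ over the blocks of size $m$. By (a), $\cE_{\bV_i}(v)^{1/p}\lesssim r_m/r_n$. If $z\in V_i$ and $z_1=0$, then $|v(z)|=\frac12|v(z)-v(z-e_1)|$. The analogous identity holds for $1-v$ on the opposite face. So resetting $v$ to $0$ and $1$ on these faces produces a function with $\cE_{V_i}^{1/p}\lesssim r_m/r_n$. Hence $r_{i+m}\lesssim r_ir_m$.

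Together with \eqref{eq_super} and Fekete's lemma, this gives $r_n\asymp\lambda^n$ and $N^{1/p}\lambda\ge L$. The straight crossing provided by (GSC4) and Lemma \ref{lem_dual}(a) give $\lambda\le L^{1/p'}$.
\end{proof}

\section{Some results on optimal potentials}\label{sec_potential}

In Sections \ref{sec_potential}--\ref{sec_C1}, exponents lie in a fixed compact interval $I\subseteq(1,+\infty)$, and constants may also depend on $I$.

Fix $n\ge1$, and write $u$ for the extension of $u_n$ to $\bV_n$. Let
$$\nu(x)=\nu_{n,p}(x):=\frac{R_n}{2}\sum_{x\in e\subseteq\bV_n}|\nabla_eu|^p.$$
This is a probability measure on $V_n$, and the other two copies carry its mirror images. Let $\gamma$ be the concatenation of the optimal crossing with its two mirror images. It joins the two ends of $\bV_n$, and $u$ is non-decreasing along it. Its density satisfies
\begin{equation}\label{eq_eta}
\eta(x)\lesssim\lambda^n\nu(x)^{1/p'}.
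\end{equation}

A block of size $n-j$ in $\bV_n$ is said to have \emph{level $j$}. Neighborhoods $Q^{(k)}$ are taken in $\bV_n$, and $Q^{(1)}$ is connected by (GSC3). By Lemma \ref{lem_flux} and Proposition \ref{prop_PI}, if $Q$ has level $j$, then
\begin{equation}\label{eq_upper}
\eta[Q]\lesssim\lambda^j\nu(Q^{(1)})^{1/p'},\qquad|u_Q-u_{Q'}|\lesssim\lambda^{-j}\nu(Q\cup Q')^{1/p}.
\end{equation}
Here $Q'$ is either adjacent to $Q$ or a block of depth $1$ in $Q$.

We say that $Q$ is \emph{$D$-doubling} if $0<\nu(Q^{(3)})\le D\nu(Q)$, and \emph{central} if it is contained in $V_n$ and has level at least $1$. On doubling blocks, both estimates in \eqref{eq_upper} can be reversed.

\begin{lemma}\label{lem_reverse}
For any $D\ge1$ there are $k_1\ge1$ and $c_1>0$ such that every central $D$-doubling block $Q$, of level $j$ and size at least $k_1$, satisfies the following.
\begin{enumerate}[label=\textup{(\alph*)}]
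\item $\eta[Q^{(1)}]\ge c_1\lambda^j\nu(Q)^{1/p'}$.
\item There are adjacent blocks $A,B\subseteq Q^{(1)}$ of depth $k_1$ with $|u_A-u_B|\ge c_1\lambda^{-j}\nu(Q)^{1/p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=n-j$, and let $Z$ be uniform on $\{1,\ldots,L^m\}$ and independent of $\gamma$. Let $\Omega\subseteq Q^{(1)}$ be the set of points of $\bV_n$ at $\ell^\infty$-distance at most $Z$ from $\square_Q$. On the event that $\gamma$ meets $\Omega$, let $\xi^-$ and $\xi^+$ be its first and last points in $\Omega$.

The ends of $\gamma$ lie outside $\Omega$, so $\xi^\pm$ are at distance exactly $Z$ from $\square_Q$. This distance takes at most $L^{m-i}$ values on a block $P$ of depth $i$. Hence
$$\bP(\xi^\pm\in P)\le L^{-i}\eta[P].$$
Every edge meeting $Q$ lies in $\Omega$, and $u$ is monotone along $\gamma$. By Lemma \ref{lem_dual}(b),
$$\nu(Q)\le\bE\sum_{e\in\gamma,\ e\cap Q\ne\emptyset}|\nabla_eu|\le\bE\big[u(\xi^+)-u(\xi^-);\ \gamma\cap\Omega\ne\emptyset\big].$$

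For $k\le m$, let $O_k$ be the oscillation of the averages of $u$ over the blocks of depth $k$ in $Q^{(1)}$. Telescoping from depth $k$ to depth $m$ and using \eqref{eq_upper}, we get
$$\nu(Q)\le\eta[Q^{(1)}]\,O_k+C\sum_{i\ge k}L^{-i}\sum_{P\subseteq Q^{(1)}\text{ of depth }i}\nu(P^{(1)})\le\eta[Q^{(1)}]\,O_k+CL^{-k}D\nu(Q).$$
Choose $k_1$ with $CL^{-k_1}D\le1/2$. Then $\eta[Q^{(1)}]\,O_{k_1}\ge\nu(Q)/2$.

On the other hand, \eqref{eq_upper} gives
$$\eta[Q^{(1)}]\le C_D\lambda^j\nu(Q)^{1/p'},\qquad O_{k_1}\le C_D\lambda^{-j}\nu(Q)^{1/p}.$$
So both factors also satisfy the matching lower bounds. This is (a). Part (b) follows because the blocks of depth $k_1$ in $Q^{(1)}$ form a connected graph with at most $3^dN^{k_1}$ vertices.
\end{proof}

The next result is the key step. It says that if one piece of energy is carried by few blocks, then a definite part of any other piece is carried by comparably few blocks. The two pieces may belong to different exponents.

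\begin{proposition}\label{prop_overlap}
For any $D\ge1$ there are $k_0\ge1$, $c_0\in(0,1)$ and $C_0\ge1$ with the following property. Let $s\ge1$, and let $p,q\in I$ satisfy $|p-q|\le1/s$. Let $Q$ and $\bar Q$ be central $D$-doubling blocks for $\nu=\nu_{n,p}$ and $\bar\nu=\nu_{\bar n,q}$, respectively, both of size at least $s+k_0$. Suppose that $\bar T$ is a union of $\ell$ blocks of depth $s$ in $\bar Q^{(3)}$, and that
$$\bar\nu(\bar Q^{(3)}\setminus\bar T)\le c_0\bar\nu(\bar Q).$$
Then some union $T$ of at most $C_0\ell$ blocks of depth $s$ in $Q^{(1)}$ satisfies $\nu(T)\ge c_0\nu(Q)$.
\end{proposition}

\begin{proof}
Constants may depend on $D$. A bar marks the objects associated with $(\bar n,q)$. Let $j,\bar j$ be the levels of $Q,\bar Q$. We take $k_0=k_1+k$, where $k$ is chosen in Step 3.

\emph{Step 1: a crossing.} By Lemma \ref{lem_reverse}(a), some block of level $\bar j$ in $\bar Q^{(1)}$ is met by $\bar\gamma$ with probability $\gtrsim\bar\lambda^{\bar j}\bar\nu(\bar Q)^{1/q'}$. Condition on this event, fold the subpath given by Lemma \ref{lem_flux}, and record the blocks of depth $s$ that it visits. This is a random crossing of $V_s$. By \eqref{eq_upper}, its density $\zeta$ satisfies
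$$\zeta(z)\lesssim\bar\lambda^s\sum_P\Big(\frac{\bar\nu(P^{(1)})}{\bar\nu(\bar Q)}\Big)^{1/q'}.$$
The sum is over the at most $5^d$ blocks $P\subseteq\bar Q^{(2)}$ of depth $s$ that fold onto the block with index $z$.

Let $W\subseteq V_s$ be the smallest $\cO$-invariant set containing the folded index of each such $P$ for which $P^{(1)}$ meets $\bar T$. Then $\#W\lesssim\ell$, and
$$\|\zeta\|_{q'}\lesssim\bar\lambda^s,\qquad\|\zeta1_{V_s\setminus W}\|_{q'}\lesssim c_0^{1/q'}\bar\lambda^s.$$
Since $\#V_s=N^s$ and $|p-q|\le1/s$, the norms $\|\cdot\|_{p'}$ and $\|\cdot\|_{q'}$ on $V_s$ differ by a factor at most $N$. Lemma \ref{lem_dual} then gives $\bar\lambda^s\asymp\lambda^s$. With $\theta=\min_{q\in I}1/q'$, we conclude that
\begin{equation}\label{eq_zeta}
\|\zeta\|_{p'}\lesssim\lambda^s,\qquad\|\zeta1_{V_s\setminus W}\|_{p'}\lesssim c_0^\theta\lambda^s.
\end{equation}

\emph{Step 2: a function.} Take $A,B\subseteq Q^{(1)}$ from Lemma \ref{lem_reverse}(b). The blocks $P_y\subseteq A\cup B$ of depth $k_1+k+s$ are indexed by the points $y$ of a union $U$ of two adjacent blocks of size $k+s$. Let
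$$f(y)=\lambda^j\nu(Q)^{-1/p}u_{P_y},\qquad y\in U.$$
The averages of $f$ over the two halves of $U$ differ by at least $c_1$. By \eqref{eq_upper}, with constants independent of $k$,
\begin{equation}\label{eq_f}
|\nabla f|(y)\lesssim\lambda^{-k-s}\Big(\frac{\nu(P_y^{(1)}\cap Q^{(1)})}{\nu(Q)}\Big)^{1/p},\qquad\cE_U(f)^{1/p}\lesssim\lambda^{-k-s}.
\end{equation}

\emph{Step 3: pairing.} By Lemma \ref{lem_weighted} and Proposition \ref{prop_PI},
$$c_1\le\sum_{y\in U}\widetilde\zeta(y)|\nabla f|(y)+CN^{-k/p}\lambda^{-k}\le\sum_{y\in U}\widetilde\zeta(y)|\nabla f|(y)+CL^{-k}.$$
Fix $k$ so that the last term is at most $c_1/2$. From now on constants may depend on $k$.

Let $Y=U\cap(W+L^s\bZ^d)$, so that $\#Y\lesssim\ell$. By \eqref{eq_zeta}, \eqref{eq_f} and H\"older's inequality, the sum over $U\setminus Y$ is $\lesssim c_0^\theta$. It is therefore at most $c_1/4$ if $c_0$ is small. Then the sum over $Y$ is at least $c_1/4$, and H\"older's inequality gives
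$$\sum_{y\in Y}\nu(P_y^{(1)}\cap Q^{(1)})\gtrsim\nu(Q).$$
Let $T$ be the union of the blocks of depth $s$ in $Q^{(1)}$ that meet $P_y^{(1)}$ for some $y\in Y$. There are at most $3^d\#Y$ of them, and $\nu(T)\gtrsim\nu(Q)$. Decreasing $c_0$ if necessary completes the proof.
\end{proof}

\section{Uniqueness of the entropy}\label{sec_entropy}

For a block $Q$ of size at least $t$ with $\nu(Q)>0$, let
$$H_t(Q)=\sum_{P\subseteq Q\text{ of depth }t}\frac{\nu(P)}{\nu(Q)}\log\frac{\nu(Q)}{\nu(P)}\in[0,t\log N].$$

\begin{proposition}\label{prop_entropy}
There is a continuous function $H:(1,+\infty)\to[0,\log N]$ with the following property. For any $p$, $D$ and $\eps>0$ there is $t_0$ such that
$$|H_t(Q)-tH(p)|\le\eps t$$
whenever $t\ge t_0$, $n\ge1$, and $Q$ is a central $D$-doubling block for $\nu_{n,p}$ of size at least $t$.
\end{proposition}

\begin{proof}
The heaviest block of level $1$ in $V_n$ is $3N$-doubling, so doubling blocks of arbitrarily large size exist. It therefore suffices to prove the following claim, which gives both the Cauchy property and continuity.

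\emph{Claim.} Given $D$ and $\eps\in(0,1)$, there are $t_0$ and $\tau>0$ such that the following holds for $p,q\in I$ with $|p-q|\le\tau$. Let $Q_0$ and $\bar Q_0$ be central $D$-doubling blocks for $\nu=\nu_{n,p}$ and $\bar\nu=\nu_{\bar n,q}$, of sizes at least $t\ge t_0$ and $\bar t\ge t_0$. Put $h=H_t(Q_0)/t$ and $\bar h=H_{\bar t}(\bar Q_0)/\bar t$. Then $h\le\bar h+5\eps$.

We choose constants in the order $D_1$, $\delta$, $(D_2,\kappa)$, $l_0$, $l_1$, $(t_0,\tau)$. Each depends only on $D$, $\eps$ and the preceding ones. Here $k_0,c_0,C_0$ are the constants of Proposition \ref{prop_overlap} for $D_1$, and $\delta=c_0/(2+2\cdot7^d)$. Steps 1 and 2 are carried out for both configurations.

\emph{Step 1: a scale at which the past predicts the future.} For $y\in Q_0^{(1)}$ with $\nu(y)>0$, let $Q_i(y)$ be the block of depth $i$ containing $y$, and let
$$a_{s,i}(y)=\frac1s\log\frac{\nu(Q_i(y))}{\nu(Q_{i+s}(y))}.$$
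The function $x\log^2x$ is bounded on $[0,1]$. Hence the $\nu$-average of $a_{1,i}^2$ over any block of depth $i$ is bounded by a constant depending only on $N$. By Jensen's inequality, the same holds for $a_{s,i}^2$.

Let $t_1$ be the largest multiple of $2^{l_1}$ not exceeding $t-k_0$. For $l\le l_1$, let $E_l$ be the mean of
$$\frac1{\nu(Q_0)}\int_{Q_0^{(1)}}a_{2^l,i}^2\,\mathrm{d}\nu$$
over $i\in2^l\bZ\cap[0,t_1)$. Then $0\le E_l\lesssim D$. For $s=2^l$ we have $a_{2s,i}=(a_{s,i}+a_{s,i+s})/2$, and therefore
\begin{equation}\label{eq_increment}
4(E_l-E_{l+1})=\operatorname*{mean}_{i\in2s\bZ\cap[0,t_1)}\frac1{\nu(Q_0)}\int_{Q_0^{(1)}}(a_{s,i}-a_{s,i+s})^2\,\mathrm{d}\nu.
\end{equation}
If $l_1-l_0$ is large in terms of $D/\kappa$, there is $l\in[l_0,l_1)$ for which \eqref{eq_increment} is at most $\kappa$ in both configurations. Fix this $s=2^l$, and take $\tau=2^{-l_1}$.

\emph{Step 2: selection of a block.} Choose $i$ uniformly in $2s\bZ\cap[0,t_1)$, and independently choose $x$ with law $\nu(\cdot\,|\,Q_0)$. Put
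$$\widehat Q=Q_i(x),\qquad Q=Q_{i+s}(x),\qquad a=a_{s,i}(x).$$
The block $Q$ is central and has size at least $s+k_0$.

The expectation of $a_{2s,i}(x)$ is $H_{t_1}(Q_0)/t_1$. Hence $|\bE a-h|\le\eps/2$ if $\kappa$ is small and $t_0$ is large. Also $\bE a^2\lesssim1$. By the Cauchy--Schwarz inequality, each of the events $\{a\ge h-\eps\}$ and $\{a\le h+\eps\}$ has probability at least $\pi_0:=c\eps^2$, where $c>0$ depends only on $N$.

At any depth $i\ge1$, the blocks $P\subseteq Q_0^{(1)}$ satisfy $\sum_P\nu(P^{(3)})\le7^dD\nu(Q_0)$. So those that are not $D'$-doubling have total mass at most $7^dD\nu(Q_0)/D'$. Choose $D_1$ so that, with probability at least $1-\pi_0/4$, either $i=0$ or both $Q$ and $\widehat Q$ are $D_1$-doubling.

Let $B_i$ be the set of $y\in Q_0^{(1)}$ such that $|a_{s,i}(y)-a_{s,i+s}(y)|>\eps$ or $Q_i(y)$ is not $D_2$-doubling. Up to a $\nu$-null set, it is a union of blocks of depth $i+2s$. Markov's inequality gives
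$$\bP\big(i\ne0,\ \nu(B_i\cap Q^{(3)})>\delta\nu(Q)\big)\le\frac{7^d}{\delta}\Big(\frac\kappa{\eps^2}+\frac{7^dD}{D_2}\Big).$$
This is at most $\pi_0/4$ for large $D_2$ and small $\kappa$. Finally, $\bP(i=0)\le\pi_0/4$ if $t_0$ is large.

Consequently, in each configuration we can choose $(i,x)$ so that $Q$ and $\widehat Q$ are $D_1$-doubling and $\nu(B_i\cap Q^{(3)})\le\delta\nu(Q)$. We can also require $a\ge h-\eps$ in the first configuration, and $\bar a\le\bar h+\eps$ in the second.

\emph{Step 3: comparison.} In either configuration, let $y\in Q^{(3)}\setminus B_i$ have positive mass. Write $P=Q_{i+2s}(y)$, $Q'=Q_{i+s}(y)$ and $\widehat Q'=Q_i(y)$. Then
\begin{equation}\label{eq_predict}
e^{-\eps s}\frac{\nu(Q')^2}{\nu(\widehat Q')}\le\nu(P)\le e^{\eps s}\frac{\nu(Q')^2}{\nu(\widehat Q')}.
\end{equation}
The cubes of $\widehat Q$ and $\widehat Q'$ are equal or touch, so $\nu(\widehat Q)/D_2\le\nu(\widehat Q')\le D_1\nu(\widehat Q)$. Recall that $\nu(Q)/\nu(\widehat Q)=e^{-as}$.

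In the second configuration, with selected block $\bar Q$, let $\bar T$ be the union of those $P$ for which $\bar\nu(Q')\ge\delta\bar\nu(\bar Q)$. Then
$$\bar\nu(\bar Q^{(3)}\setminus\bar T)\le(1+7^d)\delta\,\bar\nu(\bar Q)\le c_0\bar\nu(\bar Q).$$
By \eqref{eq_predict}, each block of $\bar T$ has mass at least $\delta^2D_1^{-1}e^{-(\bar h+2\eps)s}\bar\nu(\bar Q)$. So their number satisfies
$$\ell\le\delta^{-2}D_1^2e^{(\bar h+2\eps)s}.$$

In the first configuration, \eqref{eq_predict} shows that each block $P\subseteq Q^{(1)}$ of depth $s$ outside $B_i$ has mass at most $D_1^2D_2e^{-(h-2\eps)s}\nu(Q)$. Proposition \ref{prop_overlap} now yields
$$c_0\le\delta+C_0\delta^{-2}D_1^4D_2\,e^{(\bar h-h+4\eps)s}.$$
Since $\delta\le c_0/2$ and $s\ge2^{l_0}$, we obtain $h\le\bar h+5\eps$ if $l_0$ is large enough.
\end{proof}

\section{Proof of Theorem \ref{thm_C1} and Corollary \ref{cor_drop}}\label{sec_C1}

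Fix $p$ and write $H=H(p)$. For $0\le j\le n$ and $|t|\le1/2$, let
$$Z_{n,j}(t)=\sum_{Q\subseteq V_n\text{ of level }j}\nu_{n,p}(Q)^{1+t}.$$

\begin{proposition}\label{prop_moment}
For any $\eps>0$ there are $t_\eps>0$ and $C_\eps$ such that
$$|\log Z_{n,j}(t)+tjH|\le\eps|t|j+C_\eps\qquad\text{for all }0\le j\le n\text{ and }|t|\le t_\eps.$$
\end{proposition}

\begin{proof}
Let $j\ge1$ and $j+s\le n$. By Taylor's formula, for each block $Q$ of level $j$ and positive mass,
$$\sum_{P\subseteq Q\text{ of depth }s}\nu(P)^{1+t}=\nu(Q)^{1+t}\big(1-tH_s(Q)+O_s(t^2)\big).$$
The error term is uniform in $Q$, because $x^{1/2}\log^2x$ is bounded on $[0,1]$.

The blocks that are not $D$-doubling contribute to $Z_{n,j}(t)$ at most
$$D^{-1/2}\sum_Q\nu(Q^{(3)})^{1+t}\lesssim D^{-1/2}Z_{n,j}(t).$$
Here we used that every block of $\bV_n$ has the same mass as its mirror image in $V_n$. On these blocks we have $|H_s(Q)-sH|\le s\log N$, and on the others we apply Proposition \ref{prop_entropy}. Choosing first $D$ and then $s$ large, we get
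$$\Big|\frac{Z_{n,j+s}(t)}{Z_{n,j}(t)}-1+tsH\Big|\le\frac\eps2|t|s+O_s(t^2).$$
For small $|t|$, it follows that $|\log Z_{n,j+s}(t)-\log Z_{n,j}(t)+tsH|\le\eps|t|s$.

Now iterate. The at most $s$ remaining levels are handled by $Z_{n,0}=1$ and the trivial bound $|\log Z_{n,j+1}-\log Z_{n,j}|\le\log N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_C1}]
Write $\lambda(p)=\rho(p)^{1/p}$, and let $q$ be close to $p$. Using $u_{n,p}$ as a test function for the exponent $q$ gives
$$R_n(q)^{-1}\le\sum_{e\subseteq V_n}|\nabla_eu_{n,p}|^q\lesssim R_n(p)^{-q/p}Z_{n,n}\Big(\frac qp-1\Big).$$
Applying Lemma \ref{lem_dual}(a), with exponent $q$, to the optimal crossing for $p$ and using \eqref{eq_eta} gives
$$R_n(q)^{1/q}\lesssim\|\eta\|_{q'}\lesssim\lambda(p)^nZ_{n,n}\Big(\frac{q'}{p'}-1\Big)^{1/q'}.$$
Take logarithms, divide by $n$, and let $n\to+\infty$. By Proposition \ref{prop_moment}, these are the lower and the upper bound in
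$$\log\lambda(q)-\log\lambda(p)=\Big(\frac1p-\frac1q\Big)H(p)+o(|q-p|)\qquad\text{as }q\to p.$$
Hence $(\log\lambda)'(p)=H(p)/p^2$, which is continuous by Proposition \ref{prop_entropy}. Since $\beta_p/p=d_h/p+\log\lambda(p)/\log L$, the function $\beta_p$ is continuously differentiable, and
\begin{equation}\label{eq_H}
H(p)=\delta_p\log L,\qquad\frac{H(p)+\log\rho(p)}{p}=\beta_p'\log L.
\end{equation}

The numbers $\pi_e=R_n|\nabla_eu_n|^p$, $e\subseteq V_n$, form a probability vector with $\sum_e\pi_e^{1+t}\asymp Z_{n,n}(t)$. Apply Proposition \ref{prop_moment} with $\eps/2$, and Chebyshev's inequality with a small fixed $t$ of each sign. The edges with $|\log\pi_e+nH|>\eps n$ then have exponentially small total mass. Since $R_n\asymp\rho^n$ and $\eps$ is arbitrary, \eqref{eq_H} gives \eqref{eq_LD}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_drop}]
The formula for the derivative restates the definition of $\delta_p$. Proposition \ref{prop_PI}(b) gives $p\le\beta_p\le p+d_h-1$, so $\beta_p/p\to1$ as $p\to+\infty$. The integral formula follows. By \eqref{eq_H}, it remains to exclude $H=\log N$.

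Suppose that $H=\log N$. Let $D=12\cdot7^d$, take $k_1,c_1$ from Lemma \ref{lem_reverse}, and fix $s>k_1$. Call a block $Q$ \emph{uneven} if it contains a block $P$ of depth $s$ with $\nu(P)>2N^{-s}\nu(Q)$. In that case $H_s(Q)\le s\log N-c_s$, with $c_s>0$.

By Jensen's inequality and Proposition \ref{prop_moment}, the entropy of $\nu$ on $V_n$ is $n\log N-o(n)$. By the chain rule for entropy, if $n$ is large, there is a level $j\in[1,n-s]$ at which the union $B$ of the uneven blocks of $\bV_n$ satisfies $\nu(B)<3^{-d}N^{-s}/2$.

A $\nu$-random block $Q\subseteq V_n$ of level $j$ is $D$-doubling with probability at least $3/4$. It satisfies $\nu(B\cap Q^{(1)})\le N^{-s}\nu(Q)$ with probability at least $1/2$. Fix $Q$ with both properties. Then every block $P\subseteq Q^{(1)}$ of depth $s$ has $\nu(P)\le2DN^{-s}\nu(Q)$. By \eqref{eq_upper}, the averages of $u$ over two adjacent such blocks differ by
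$$\lesssim\lambda^{-j}\nu(Q)^{1/p}(N\rho)^{-s/p}=\lambda^{-j}\nu(Q)^{1/p}L^{-s\beta_p/p}.$$

The graph $V_s$ has diameter $\lesssim L^s$. Indeed, by (GSC1), (GSC2) and (GSC4), a corner of a block of size $i-1$ is joined in $\lesssim L^i$ steps to any corner of the block of size $i$ containing it. So any two blocks of depth $s$ in $Q^{(1)}$ are joined by a chain of $\lesssim L^s$ such blocks. Lemma \ref{lem_reverse}(b) now gives $c_1\lesssim L^{s(1-\beta_p/p)}$. Since $\beta_p>p$, this is false for large $s$.
\end{proof}

\section{Proof of Theorem \ref{thm_dim}}\label{sec_dim}

In this section, constants may depend on $p$ and on the self-similar $p$-energy.

Identify $x\in V_n$ with the point $L^{-n}x\in K$. Choose a subsequence of $n$ along which, for every $j$ and $z\in V_j$, the $\nu_{n,p}$-mass of the block of level $j$ with index $z$ converges. The limits define a probability measure $\widehat\nu$ on $S^{\mathbb N}$. Its image $\nu_\infty$ under the coding map $S^{\mathbb N}\to K$ is the weak limit of $\nu_{n,p}|_{V_n}$ along this subsequence.

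\begin{lemma}\label{lem_exact}
For $\nu_\infty$-a.e.\ $x$, we have $\log\nu_\infty(B(x,r))/\log r\to\delta_p$ as $r\downarrow0$.
\end{lemma}

\begin{proof}
The estimate of Proposition \ref{prop_moment} passes to the cylinders of $\widehat\nu$. Let $C_j(w)$ be the cylinder of length $j$ containing $w\in S^{\mathbb N}$. By Chebyshev's inequality and the Borel--Cantelli lemma,
$$-j^{-1}\log\widehat\nu(C_j(w))\to H\qquad\text{for $\widehat\nu$-a.e. }w.$$
Let $C_j^*(w)$ be the union of the cylinders of length $j$ whose indices in $V_j$ are within $\ell^\infty$-distance $3$ of that of $C_j(w)$. The set of $w$ with $\widehat\nu(C_j^*(w))>j^2\widehat\nu(C_j(w))$ has measure at most $7^dj^{-2}$. So almost every $w$ belongs to it for only finitely many $j$.

If $w$ codes $x$, then
$$\widehat\nu(C_j(w))\le\nu_\infty(B(x,2\sqrt dL^{-j})),\qquad\nu_\infty(B(x,L^{-j}))\le\widehat\nu(C_j^*(w)).$$
The lemma follows from \eqref{eq_H}.
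\end{proof}

Fix $f\in\cF$ and write $\Gamma=\Gamma(f)$. By (E3), there is $A_1>2\sqrt d$ such that, with $B_{j,a}=B(L^{-j}a,A_1L^{-j})$,
\begin{equation}\label{eq_contPI}
\rho^j|M_jf(a)-M_jf(b)|^p\lesssim\Gamma(B_{j,a})\qquad\text{for all adjacent }a,b\in V_j.
\end{equation}
For each $j$, the enlarged balls $3B_{j,a}$ have bounded overlap.

\begin{lemma}\label{lem_null}
There is $\eps_0>0$ with the following property. Let $E\subseteq K$ be compact and let $C'<+\infty$. Suppose that for all large $j$ and all adjacent $a,b\in V_j$,
\begin{equation}\label{eq_null}
\rho^j|M_jf(a)-M_jf(b)|^p\le C'\Gamma(3B_{j,a}\setminus E)+\eps_0\Gamma(3B_{j,a}).
\end{equation}
Then $\Gamma(E)=0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop_PI}, for any $g\in\cF$ and $i\le j$ we have $\rho^i\cE_{V_i}(M_ig)\lesssim\rho^j\cE_{V_j}(M_jg)$. With (E1), this gives
$$\cE(g)\lesssim\liminf_{j\to+\infty}\rho^j\cE_{V_j}(M_jg).$$
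Apply this to $g=f\circ F_{i,x}$ for each cell $F_{i,x}(K)$ that meets $E$. By (E2) and \eqref{eq_null},
$$\Gamma(E)\le\sum_{x:\ F_{i,x}(K)\cap E\ne\emptyset}\rho^i\cE(f\circ F_{i,x})\le C\big(C'\Gamma(O_i\setminus E)+\eps_0\Gamma(O_i)\big),$$
where $O_i$ is the $2\sqrt dL^{-i}$-neighborhood of $E$. Letting $i\to+\infty$ gives $\Gamma(E)\le C\eps_0\Gamma(E)$. Take $\eps_0<1/C$.
\end{proof}

\begin{proposition}\label{prop_ac}
If a Borel set $E\subseteq K$ is null for all the measures $(F_{j,a}\circ g)_*\nu_\infty$, where $j\ge0$, $a\in V_j$ and $g\in\cO$, then $\Gamma(E)=0$.
\end{proposition}

\begin{proof}
We may assume that $E$ is compact. Fix adjacent $a,b\in V_j$ and $k\ge1$. For large $n$, put $i=j+k+n$. Apply Lemma \ref{lem_weighted} to the function $M_if$ on the two blocks of $V_i$ with indices $a$ and $b$, and to the optimal crossing of $V_n$.

Let $\widetilde\nu_n$ be the sum of the images of $\nu_{n,p}|_{V_n}$ under $\cO$, copied into each of the $2N^k$ blocks of size $n$ in these two blocks. By \eqref{eq_eta}, \eqref{eq_contPI} and Proposition \ref{prop_PI},
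$$\lambda^j|M_jf(a)-M_jf(b)|\le C_k\sum_{y\in V_i}\widetilde\nu_n(y)^{1/p'}\Gamma(B_{i,y})^{1/p}+CL^{-k}\Gamma(3B_{j,a})^{1/p}.$$
Along our subsequence, $\widetilde\nu_n$ converges weakly to a finite sum of the measures in the statement. This sum vanishes on $E$.

Let $E_r$ be the closed $r$-neighborhood of $E$. By H\"older's inequality, the points $y\in E_r$ contribute at most $C_k\widetilde\nu_n(E_r)^{1/p'}\cE(f)^{1/p}$. This tends to $0$ if we first take the upper limit in $n$ and then let $r\downarrow0$. For large $n$, the other points contribute at most $C_k\Gamma(3B_{j,a}\setminus E)^{1/p}$. Hence
$$\rho^j|M_jf(a)-M_jf(b)|^p\le C_k\Gamma(3B_{j,a}\setminus E)+CL^{-kp}\Gamma(3B_{j,a}).$$
For large $k$ this is \eqref{eq_null}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dim}]
Enumerate the measures in Proposition \ref{prop_ac} as $\mu_1,\mu_2,\ldots$. Each is the image of $\nu_\infty$ under a similarity, so it satisfies the conclusion of Lemma \ref{lem_exact}. By Proposition \ref{prop_ac} and the Lebesgue decomposition, $\Gamma=\sum_i\Gamma_i$ with $\Gamma_i\ll\mu_i$.

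By the differentiation theorem for Radon measures on $\mathbb R^d$ \cite[Theorem 2.12]{Mat95}, the ratio $\Gamma(B(x,r))/\mu_i(B(x,r))$ has a positive finite limit for $\Gamma_i$-a.e.\ $x$. This proves the first assertion.

Since $\beta_p-d_h+\delta_p=p\beta_p'$, the first assertion and (E3) give
$$\liminf_{r\downarrow0}\frac{\log\omega_f(x,r)}{\log r}\ge\beta_p'\qquad\text{for $\Gamma$-a.e. }x.$$
Suppose that the inequality is strict on a set of positive measure. Let $s_j=2A_1L^{-j}$. By Egorov's theorem, there is a compact set $E$ with $\Gamma(E)>0$ on which, uniformly,
$$\frac{\rho^j\omega_f(x,s_j)^p}{\Gamma(B(x,s_j))}\to0\qquad\text{as }j\to+\infty.$$

Let $a,b\in V_j$ be adjacent. If $B_{j,a}$ contains a point $x\in E$, then $|M_jf(a)-M_jf(b)|\lesssim\omega_f(x,s_j)$ and $B(x,s_j)\subseteq3B_{j,a}$. So \eqref{eq_null} holds for large $j$. If $B_{j,a}$ does not meet $E$, then \eqref{eq_null} follows from \eqref{eq_contPI}. Lemma \ref{lem_null} gives $\Gamma(E)=0$, a contradiction.
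\end{proof}

\end{document}
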